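# Identifiers in Messages

Claude

*Autonomous unpublished manuscript*

### Lower Bounds for Deterministic Network Algorithms

**Abstract.** We ask whether a deterministic distributed algorithm can save communication by computing with the numeric values of identifiers, and we prove two lower bounds. First, on every network with $m$ edges, deciding the simplest global first-order sentence takes $\Omega(m)$ messages, even if nodes know the identifiers of their neighbors. This holds for asynchronous algorithms, and for polynomial-time synchronous algorithms started by a single node. Such a bound was known for comparison-based algorithms and for identifiers from an enormous range; ours needs only a polynomial range. Second, if every node sends one message to a referee, then deciding connectivity deterministically requires messages of $n^{1/3-o(1)}$ bits. The best previous bound was $\Omega(\log^3 n)$, which is tight for randomized protocols. This answers a question raised by Becker et al. in 2011.

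## 1 Introduction

This paper studies the *communication cost* of deciding *global properties* of a network whose nodes have unique identifiers.

Bollig, Bouyer and Reiter [5] gave a logical characterization of a broad class of deterministic network algorithms. Their distributed register automata can copy and compare identifiers, but cannot compute with them. On ordered graphs, these automata decide exactly the properties definable in functional fixpoint logic. The restriction to comparisons thus leaves them considerable expressive power. Its effect on efficiency is less clear, and the authors close by asking how much time and how many messages are needed to evaluate formulas.

For sparse networks, much is known. Grumbach and Wu [10] showed that first-order formulas can be evaluated *frugally*, with $O(\log n)$ bits per link, on planar and bounded-degree networks. Blin et al. [4] obtained fast algorithms on all classes of bounded expansion. In such networks, one message per edge is cheap. In a dense network, it is natural to hope that most edges need not be used at all, since nodes that know their neighbors' identifiers might summarize them by checksums.

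Awerbuch, Goldreich, Peleg and Vainish [3] proved that comparison-based algorithms cannot do this: broadcasting takes $\Omega(m)$ messages. Using Ramsey's theorem, they extended the bound to general deterministic algorithms, provided that identifiers come from an enormous range. For the usual polynomial range, King, Kutten and Thorup [12] showed that random hashing breaks the barrier. Their synchronous Monte Carlo algorithm builds a spanning tree with $\tilde O(n)$ messages. Mashreghi and King [13] achieved $\tilde O(n^{3/2})$ messages in asynchronous networks. To our knowledge, neither an $o(m)$ upper bound nor a superlinear lower bound was known for general deterministic algorithms in either setting.

A similar gap appears when every node sends a single summary of its neighborhood to a referee. Becker et al. [6] introduced this model to study frugal computation, and asked whether connectivity and bipartiteness can be decided with $O(\log n)$ bits per node. With shared randomness, $O(\log^3 n)$ bits suffice for connectivity [1], and this is optimal [17]. With private randomness, $\tilde O(\sqrt n)$ bits suffice [11]. For deterministic protocols, we know of no lower bound beyond the randomized one. The closest result is due to Robinson and Tan [16]. It concerns $k$-edge-connectivity and grows linearly with $k$, so it says nothing about connectivity itself.

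**Contributions.** We show that randomness is essential in both models. Our algorithms may have unbounded memory and may perform arbitrary computations on identifiers. The first bound applies to every topology, and already to the sentence $\exists x\,\langle a\rangle x$, which says that some node has label $a$.

**Theorem 1.** *Let $H$ be a connected graph with $n\ge2$ nodes and $m$ edges, in which no node has label $a$. Let $N\ge(4n)^6$. Consider a deterministic algorithm that decides $\exists x\,\langle a\rangle x$ on networks with identifiers below $N$, using messages of $O(\log N)$ bits. Suppose that it is asynchronous, or that it is synchronous, started by a single node, and runs for $N^{O(1)}$ rounds. Then it sends $\Omega(m)$ messages on $H$ for some assignment of identifiers.*

The bound carries over, up to an additive $O(n)$, to broadcasting, spanning trees and leader election. For $m\ge n\log n$, it is matched by classical algorithms that only copy and compare identifiers. For these tasks, the restriction adopted in [5] therefore costs no messages. The theorem does not cover synchronous networks in which all nodes start together. Our second result has no such caveat: all nodes are active and know $n$.

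**Theorem 2.** *Every deterministic one-round protocol that decides connectivity of $n$-node graphs uses messages of $\Omega(n^{1/3}/\log^{4/3}n)$ bits. The same holds for bipartiteness of connected graphs.*

Both proofs build on earlier ideas. Rewiring unused edges goes back to [3]. We replace Ramsey's theorem by an encoding argument, which fixes predictable coordinates until none remains, much as in lifting theorems [9]. From [16] we take the idea of splitting a small set of high-degree nodes at random and finding indistinguishable neighborhoods across the split. The new step is to use the spread lemma [2,7] to move the common part of these neighborhoods onto private nodes.

Section 2 fixes notation, and Sections 3 and 4 introduce the two models. Section 5 states the key propositions and outlines their proofs, and Section 6 lists open problems. Complete proofs are in the appendices.

## 2 Preliminaries

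We write $[n)=\{0,\dots,n-1\}$ and take logarithms in base 2. Graphs are finite, simple and undirected. A *network* is a connected graph whose nodes are integers in $[N)$, called *identifiers*, and carry labels from a fixed finite set. The labels include $a$ and at least one other symbol.

We use two published results. The first is Shannon's source coding bound.

**Fact 3.** *Let $X$ be uniform on a finite set $\Omega$, and let $Y$ be independent of $X$. If $X$ can be recovered from $Y$ and a random word $C$ of a prefix-free code, then $\mathbb E|C|\ge\log|\Omega|$.*

The second is the spread lemma. A random subset $S$ of a finite set $V$ is *$\kappa$-spread* if $\Pr[R\subseteq S]\le\kappa^{-|R|}$ for all $R\subseteq V$.

**Fact 4** ([7], building on [2]; see also [15]). *There is a constant $C_0$ with the following property. Let $S$ be a $\kappa$-spread random subset of $V$ that always has size at most $\ell$, where $\ell\ge2$. Select each element of $V$ independently with probability $p\ge C_0\log\ell/\kappa$. Then, with probability at least $1/2$, the selected set contains a possible value of $S$.*

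## 3 Message-passing algorithms

Initially, a node knows $N$, its own identifier and label, and the identifiers of its neighbors. This assumption is usually called $\mathrm{KT}_1$. Fix a constant $b$.

**Definition 5 (Algorithm).** An *algorithm* determines the actions of each node as a function of its initial knowledge and its observations so far. A node may send messages of at most $b\log N$ bits to individual neighbors, and it may produce one irrevocable output. The recipient of a message learns the sender. There are two modes of execution.

- In the *asynchronous* mode, every node takes an initial step, and one further step for each message it receives. An adversary schedules the steps, but must eventually start every node and deliver every message.
- In the *centralized* mode, nodes work in at most $N^b$ synchronous rounds and know the round number. One designated node, the *initiator*, is awake at the start. Every other node sleeps until it receives a message.

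An algorithm *decides* a property if no node ever outputs NO on a network that has the property, while on every other network some node outputs NO in every execution. This weak requirement covers the usual convention of distributed decision, as well as algorithms in which a leader announces the answer.

The bound on the number of rounds cannot be dropped. With unlimited time, a token could traverse the network in $O(n)$ messages, encoding the set of visited nodes in its waiting times.

**Example 6 (Echo).** The initiator floods the network. Each node takes the first neighbor it hears from as its parent, and later reports whether its subtree contains the label $a$. This decides $\exists x\,\langle a\rangle x$ with $O(m)$ messages. In the asynchronous mode, one can first build a spanning tree with $O(m+n\log n)$ messages [8]. ∎

**Example 7 (Fingerprints).** Let $p\in[N^2,2N^2]$ be prime. The initiator picks a random $r\in[p)$ and sends it to its neighbors. Each neighbor returns its label and the value $\prod_u(r-u)\bmod p$, where $u$ ranges over its closed neighborhood. If all values equal the initiator's own, it concludes that it has heard from the whole network. Otherwise it runs Example 6.

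This randomized algorithm errs with probability at most $1/N$ on any network. On a complete graph it sends only $2(n-1)$ messages, whereas Theorem 1 requires $\Omega(n^2)$. ∎

We describe an execution through what its nodes observe. A *finite execution* is an initial part of an execution, consisting of finitely many steps or complete rounds.

**Definition 8 (Transcript).** The *transcript* of a node $v$ in a finite execution records its steps, the messages it sends and receives with their recipients and senders, and its output. In the centralized mode, it records the round of each such event and the total number of rounds.

A set $Y$ of identifiers is *consistent* with this transcript if two conditions hold:

1. $Y$ contains all recorded senders and recipients.
2. If $v$ has neighborhood $Y$ and receives the recorded messages, then it sends exactly the recorded messages and gives the recorded output, at the recorded steps or rounds.

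The true neighborhood of $v$ is always consistent. We consider transcripts only for algorithms with a constant number of possible outputs. There is then a constant $\alpha\ge1$, depending on $b$, and a prefix-free encoding such that the transcript of a node that sends or receives $M_v$ messages takes at most
$$\alpha\,(M_v+1)\log N\tag{1}$$
bits.

## 4 One-round protocols

In the second model, the nodes are exactly $0,\dots,n-1$, and the graph need not be connected.

**Definition 9 (Protocol).** A *one-round protocol with $k$-bit messages* assigns to each node $v\in[n)$ a function $f_v$ from subsets of $[n)$ to strings of at most $k$ bits. Node $v$ applies $f_v$ to its neighborhood and sends the result to a referee. The protocol *decides* a property if the $n$ messages determine whether the graph has it.

Each edge is seen by both of its endpoints, so the inputs of the nodes cannot be varied independently. Finding useful collisions is delicate even for a single node.

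**Example 10 (Two obstacles).** Suppose that $f_v$ reports the smallest neighbor. Then two nonempty neighborhoods with the same message are never disjoint. Suppose that it also reports the degree and the first $d$ power sums of the neighbors' identifiers. Then two distinct neighborhoods with the same message must each have more than $d$ elements outside the other, by Newton's identities. A lower bound must therefore handle collisions that have both a common part and a large difference. ∎

## 5 Fooling deterministic algorithms

We begin with Theorem 1. Let $H$ be a connected labeled graph on the vertices $1,\dots,n$, with an initiator if the mode requires one. Let $N\ge(4n)^6$, and let $L$ be the largest power of two that is at most $N/(4n)$. Choose disjoint sets $W_1,\dots,W_n\subseteq[N)$ of size $L$.

For $x\in W_1\times\dots\times W_n$, let $H_x$ be the network obtained by giving vertex $i$ the identifier $x_i$. Fix an algorithm and, for each $x$, a finite execution on $H_x$. Let $M_i$ be the number of messages that vertex $i$ sends or receives in it. All expectations refer to a uniformly random $x$.

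A *splice* of $H_x$ is a network that contains the nodes of $H_x$, with their labels, and at least one new node. We require that each old node have a neighborhood consistent with its transcript. The old nodes can thus repeat their execution without noticing the new ones.

**Proposition 11.** *Let $F$ be a set of edges such that $H-F$ is connected, and let $S$ be the set of their endpoints. If*
$$|F|>\sum_{i\in S}\bigl(4\alpha\,\mathbb E[M_i]+5\alpha\bigr),$$
*then some $H_x$ has a splice with at most $2|F|$ new nodes, all from $W_1\cup\dots\cup W_n$.*

*Proof (sketch).* Each node guesses its neighbors' identifiers from its transcript and from the edges revealed so far. Whenever a guess about an unrevealed edge is correct, we reveal that edge to both endpoints. A correct guess saves $\log L$ bits in a description of a random neighborhood, whereas naming the edge costs only about $\log n$ bits at each endpoint. Short transcripts therefore allow few correct guesses.

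When the process stops, both endpoints of every unrevealed edge guess wrongly. We delete that edge and connect each endpoint to a new node with the identifier it guessed. See Appendix A. ∎

Theorem 1 follows by giving a new node the label $a$. The proposition also has the following consequences, proved in Appendix A.

**Corollary 12.** *Under the assumptions of Theorem 1 on the algorithm and on $N$, the following hold.*

1. *On every connected graph, $\Omega(m)-O(n)$ messages are needed to wake all nodes in the centralized mode, to elect a leader in the asynchronous mode, or to let all nodes output their incident edges in a spanning tree in either mode.*
2. *If the nodes are told the size of the network up to a factor of two, deciding $\exists x\,\langle a\rangle x$ still takes $\Omega(n^{3/2})$ messages on the complete graph.*
3. *Theorem 1 also holds for the expected number of messages of randomized algorithms that never err.*

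For Theorem 2, there are no sleeping nodes to absorb the changes. We instead use collisions whose parts lie in prescribed regions of the graph.

**Proposition 13.** *There is a constant $C\ge8$ with the following property. Let $k\ge1$, $t=k+2$ and $w=\lceil Ct\log^2t\rceil$. Let $f$ map the subsets of a finite set $W$, with $|W|\ge w$, to strings of at most $k$ bits. Color the elements of $W$ independently and uniformly with $0$, $1$ and $2$. With probability at least $1/2$, there are a set $D$ of color $0$ and nonempty sets $X^1$ and $X^2$ of colors $1$ and $2$ such that*
$$f(D\cup X^1)=f(D\cup X^2).$$

*Proof (sketch).* Choose a random $t$-set, and then a second one with the same message. The two sets may be strongly correlated, but each is uniform on its own. This suffices to make the triple formed by their intersection and their two differences spread. Fact 4 then finds such a triple that matches the colors. See Appendix B. ∎

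To deduce Theorem 2, we use colors 1 and 2 for two small regions shared by many nodes, and color 0 for a region private to each node. Each of these nodes can then move its edges from one shared region to the other without changing its message. The shared regions send too few bits to determine all these choices. Two choices that they confuse yield a connected graph and a disconnected graph with identical messages.

## 6 Conclusion

In the settings of Theorem 1, arithmetic on identifiers does not reduce the number of messages needed to build a spanning tree or to evaluate a basic global sentence. In the one-round model, determinism raises the cost of connectivity from polylogarithmic to polynomial.

Three questions remain. The first concerns synchronous algorithms in which all nodes start together, as in [5] and [12]. The new nodes of a splice would then be active, and our proof does not keep them silent. The second is whether the bound $\Omega(n^{3/2})$ for networks of approximately known size can be raised to $\Omega(n^2)$. The third is to close the gap between Theorem 2 and the trivial upper bound of $n$ bits.

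## A From few messages to a larger network

### A.1 Replaying an execution

**Lemma 14.** *Every splice of $H_x$ has an execution that begins with the fixed finite execution on $H_x$. During this part, the new nodes take no steps and receive no messages. This holds whatever the labels of the new nodes and the edges among them.*

*Proof.* In the asynchronous mode, use the same schedule and postpone the start of the new nodes. In the centralized mode, use the same initiator.

We argue by induction on steps or rounds. Suppose that every old node has so far received exactly its recorded messages. By consistency, it sends exactly its recorded messages and gives its recorded output. All recorded recipients are old nodes, and consistency ensures that they are still its neighbors. So the next deliveries are again the recorded ones. No message reaches a new node, so in the centralized mode the new nodes remain asleep. ∎

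If all asynchronous nodes are required to start at once, we can instead delay the messages of the new nodes. The old nodes then behave in the same way.

### A.2 Proof of Proposition 11

Put $\lambda=\lceil\log n\rceil+1$. Since $L>N/(8n)$ and $N\ge(4n)^6$, we have $L\ge(4n)^4$ and $L^2\ge N$. Hence
$$\lambda\le\tfrac14\log L\qquad\text{and}\qquad\log N\le2\log L.\tag{2}$$

**Revealing edges.** Fix $x$, and let $\tau_i$ be the encoded transcript of vertex $i$. We maintain a set $K$ of *revealed* edges, initially $E(H)\setminus F$.

A *candidate* for $i$ is a tuple $y=(y_j)_j$, indexed by the neighbors $j$ of $i$ in $H$, such that

- $y_j\in W_j$ for every $j$;
- $y_j=x_j$ whenever $ij\in K$;
- the set of entries of $y$ is consistent with the transcript of $i$.

The true identifiers always form a candidate. The *guess* $y^i$ of $i$ is its lexicographically first candidate.

As long as there is an ordered pair $(i,j)$ with $ij\in E(H)\setminus K$ and $y^i_j=x_j$, take the first such pair, add $ij$ to $K$, and *charge* this edge to $i$. The guesses are recomputed after each addition. When the process stops, we have
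$$y^i_j=x_j\iff ij\in K\qquad\text{for all adjacent }i,j.\tag{3}$$

**Counting revealed edges.** For $i\in S$, let $d_i$ be the number of edges of $F$ at $i$. Let $e_i$ be the number of these that end up revealed, and let $c_i$ be the number charged to $i$. Writing $c=|K\cap F|$ for the final set $K$, we have
$$\sum_{i\in S}c_i=c,\qquad\sum_{i\in S}e_i=2c.$$

Fix $i\in S$. Let $X$ be the tuple of identifiers $x_j$ with $ij\in F$, and let $Y$ consist of all other coordinates of $x$. Then $X$ is uniform on a set of size $L^{d_i}$ and independent of $Y$. We encode $X$ by writing the following:

1. The transcript $\tau_i$.
2. The number $e_i$, using $\lambda$ bits.
3. For each revealed edge $ij\in F$, in the order of revelation, the vertex $j$ and a bit saying whether the edge was charged to $i$. This takes $\lambda$ bits. If the edge was not charged to $i$, we append $x_j$, using $\log L$ bits.
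4. The remaining entries of $X$, in the order of their indices, using $\log L$ bits each.

This code is prefix-free. A decoder who knows $Y$ can recover $X$ as follows. It processes the list in item 3 in order. When it reaches an edge $ij$ charged to $i$, it knows $x_i$, the transcript of $i$, all edges at $i$ revealed earlier, and the identifiers at their other ends. These data determine the guess of $i$ at that moment. The decoder computes this guess and reads off $x_j=y^i_j$. All other entries are given explicitly.

The code word has length
$$|\tau_i|+(e_i+1)\lambda+(d_i-c_i)\log L.$$
By Fact 3, its expected length is at least $d_i\log L$. Therefore
$$\mathbb E[c_i]\log L\le\mathbb E|\tau_i|+(\mathbb E[e_i]+1)\lambda.$$
Summing over $i\in S$ and applying (1) and (2) gives
$$\mathbb E[c]\le2\alpha\sum_{i\in S}(\mathbb E[M_i]+1)+\tfrac12\mathbb E[c]+\tfrac14|S|.$$
Since $\alpha\ge1$, it follows that
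$$\mathbb E[c]\le\sum_{i\in S}\bigl(4\alpha\,\mathbb E[M_i]+5\alpha\bigr)<|F|.$$
So, for some $x$, at least one edge remains unrevealed.

**Building the splice.** Fix such an $x$ and its final guesses. Keep the edge $x_ix_j$ for every $ij\in K$. Replace every unrevealed edge $ij$ by the two edges $x_iy^i_j$ and $x_jy^j_i$, creating their other endpoints if necessary.

By (3), the identifier $y^i_j\in W_j$ differs from $x_j$. Since the sets $W_1,\dots,W_n$ are disjoint, it is not the identifier of any old node. The same holds for $y^j_i$. Thus we have created at least one and at most $2|F|$ new nodes.

Again by (3), the neighborhood of $x_i$ is now exactly the set of entries of $y^i$, which is consistent with its transcript. The graph is connected because it contains $H-F$ and every new node is adjacent to an old one. It is therefore a splice. ∎

### A.3 Proof of Theorem 1

For each $x$, run the algorithm on $H_x$. In the asynchronous mode, use any fixed scheduling rule, for instance first in, first out. Since $H$ has no label $a$, some node outputs NO. Stop after the first step or round in which this happens, and let $M$ be the number of messages sent.

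No $H_x$ has a splice. Otherwise we could give a new node the label $a$, and Lemma 14 would yield a wrong output. Apply Proposition 11 with $F$ the set of edges outside a spanning tree of $H$. Since $\sum_iM_i\le2M$, we obtain
$$m-n+1\le8\alpha\,\mathbb E[M]+5\alpha n.\tag{4}$$

We also always have $M\ge n-1$. In the asynchronous mode, every node other than the one that outputs NO must have sent a message. If one had not, we could relabel it with $a$ and postpone its steps, and NO would still be output. In the centralized mode, every node other than the initiator must have been sent a message. If one had not, it would have slept throughout, and we could again relabel it.

Hence $n\le2M$, and (4) gives
$$m\le8\alpha\,\mathbb E[M]+6\alpha n\le20\alpha\,\mathbb E[M].$$
Some assignment of identifiers therefore requires at least $m/(20\alpha)$ messages. ∎

### A.4 Proof of Corollary 12

*Part 1.* For waking all nodes, use the entire execution of $N^b$ rounds. In a splice, the new nodes would never wake. So no splice exists, and (4) holds.

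For leader election, stop when the first node declares itself leader. Since $2nL\le N$, we can choose two disjoint families of sets $W_i$. If (4) failed for both, we would obtain two splices with disjoint identifiers. Join a new node of one to a new node of the other. By the argument of Lemma 14, both finite executions can be replayed in the resulting network, which produces two leaders. So (4) holds for at least one family.

For spanning trees, suppose that each node learns its incident tree edges. The nodes can then decide $\exists x\,\langle a\rangle x$ by passing one bit inward from the leaves. This takes $O(n)$ further messages and rounds, so Theorem 1 applies, with $b$ increased by one.

*Part 2.* Let $H$ be complete, and give the nodes the size estimate $2n$. Put $s=\lfloor\sqrt n\rfloor$. Let $S$ consist of the $s$ vertices with the smallest values of $\mathbb E[M_i]$, and let $F$ be the set of edges inside $S$. Then $H-F$ is connected, and
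$$\sum_{i\in S}\mathbb E[M_i]\le 2s\,\mathbb E[M]/n.$$
A splice from Proposition 11 would have at most $n+s^2\le2n$ nodes, so the estimate would still be valid for it. As before, no such splice can exist. Hence
$$\frac{s(s-1)}2\le\frac{8\alpha s\,\mathbb E[M]}n+5\alpha s,$$
which gives $\mathbb E[M]=\Omega(n^{3/2})$.

*Part 3.* Fix the shared random bits and the private random bits of every possible identifier. There are finitely many networks and countably many finite schedules. So almost every such choice gives a deterministic algorithm that never outputs a wrong NO, and that outputs NO in each of the executions used in Section A.3. The bound $\mathbb E[M]\ge m/(20\alpha)$ holds for each of these algorithms. Averaging over the random bits and then choosing $x$ proves the claim. ∎

## B From short messages to indistinguishable graphs

### B.1 Proof of Proposition 13

**A spread collision.** Choose $Z_1$ uniformly among the $t$-subsets of $W$. Then choose $Z_2$ uniformly among the $t$-subsets with $f(Z_2)=f(Z_1)$. The set $Z_2$ is also uniform among all $t$-subsets.

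There are fewer than $2^{k+1}$ messages, and $\binom{|W|}t\ge(|W|/t)^t\ge2^t$. Each message that occurs contributes exactly $1/\binom{|W|}t$ to the probability that $Z_1=Z_2$. Thus
$$\Pr[Z_1=Z_2]\le2^{k+1}/2^t=1/2.$$

Define a subset of $V=W\times\{0,1,2\}$ by
$$S=\bigl((Z_1\cap Z_2)\times\{0\}\bigr)\cup\bigl((Z_1\setminus Z_2)\times\{1\}\bigr)\cup\bigl((Z_2\setminus Z_1)\times\{2\}\bigr).$$
It has at most $2t$ elements, and their first coordinates are distinct.

Let $R\subseteq V$ be nonempty. If two elements of $R$ have the same first coordinate, then $R\subseteq S$ is impossible. Otherwise, for $i\in\{1,2\}$, let $R_i$ be the set of $u\in W$ such that $(u,0)$ or $(u,i)$ belongs to $R$. For at least one $i$, we have $|R_i|\ge|R|/2$. Since $R\subseteq S$ implies $R_i\subseteq Z_i$, and $Z_i$ is uniform,
$$\Pr[R\subseteq S]\le(t/|W|)^{|R|/2}.$$

From now on, condition on $Z_1\ne Z_2$. This at most doubles probabilities, so $S$ is $\kappa$-spread for $\kappa=\frac12\sqrt{|W|/t}$. If $C$ is large enough, then $\kappa\ge3C_0\log(2t)$.

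**Matching the colors.** Give each element of $W$ each of the three colors independently with probability $1/3$. At this stage, an element may have several colors or none. Call the outcome a *success* if, viewed as a subset of $V$, it contains a possible value of $S$. By Fact 4, success has probability at least $1/2$.

We now pass to the coloring in the proposition, one element at a time, by a coupling in the style of McDiarmid [14]. Fix the colors of all elements except $u$. Every possible value of $S$ uses at most one color of $u$. So either success is already certain, or there is a set $J\subseteq\{0,1,2\}$ such that success occurs exactly when $u$ has a color in $J$.

With independent colors, the latter event has probability $1-(2/3)^{|J|}$. With exactly one uniform color, it has probability $|J|/3$, which is at least as large. Hence the replacement does not decrease the probability of success.

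After all replacements, a success gives distinct sets $Z_1,Z_2$ of equal size and with the same message. The sets
$$D=Z_1\cap Z_2,\qquad X^1=Z_1\setminus Z_2,\qquad X^2=Z_2\setminus Z_1$$
have colors $0$, $1$ and $2$, and the last two are nonempty. ∎

### B.2 Proof of Theorem 2

Fix a protocol with $k$-bit messages, where $k\ge1$. Take $w$ from Proposition 13, and put $r=5w(k+1)$. We show that the protocol fails if
$$n\ge2+2r+w(r+2).\tag{5}$$
The right-hand side is $O(k^3\log^4(k+2))$, so this proves the theorem.

**Assigning roles.** By (5), we can reserve the following disjoint sets of nodes:

- two *hubs* $h_1,h_2$;
- a set $A$ of $r$ *switches*;
- a *handle* $v'$ for each switch $v$;
- a pool $U$ of $w(r+2)$ nodes.

Place each node of $U$ independently and uniformly in one of the $r+2$ classes $B_1$, $B_2$ and $P_v$ for $v\in A$. Write $B=B_1\cup B_2$.

Call a switch $v$ *good* if there are $D_v\subseteq P_v$ and nonempty sets $X_v^1\subseteq B_1$ and $X_v^2\subseteq B_2$ such that
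$$f_v(\{v'\}\cup D_v\cup X_v^1)=f_v(\{v'\}\cup D_v\cup X_v^2).\tag{6}$$

The size of $W=P_v\cup B$ has mean $3w$ and variance at most $3w$. By Chebyshev's inequality, it is below $w$ with probability at most $3/(4w)<1/10$. Conditional on $W$, its elements are distributed independently and uniformly among $P_v$, $B_1$ and $B_2$. Applying Proposition 13 to the function $Z\mapsto f_v(\{v'\}\cup Z)$ shows that $v$ is good with probability at least $9/20$.

Let $A^*$ be the set of good switches. Then
$$\mathbb E\bigl[|A^*|-(k+1)|B|\bigr]\ge\tfrac9{20}r-2w(k+1)>0.$$
Fix a partition of $U$ for which
$$|A^*|>(k+1)|B|,\tag{7}$$
and fix sets satisfying (6) for every good switch.

**A family of graphs.** For $y,z\in\{1,2\}^{A^*}$, define $G(y,z)$ by the following edges:

1. Join $h_i$ to every node of $B_i$, for $i=1,2$.
2. For each $v\in A^*$, join the handle $v'$ to $h_{y_v}$.
3. For each $v\in A^*$, join $v$ to every node of $\{v'\}\cup D_v\cup X_v^{z_v}$.
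4. Join to $h_1$ every node that is not a hub and has no edge from items 1–3.

The set of nodes in item 4 does not depend on $y$ or $z$. The sets $D_v$ are pairwise disjoint, so their elements are leaves.

There are three kinds of nodes. A good switch sends the same message for all $y$ and $z$, by (6). The neighborhood of a node in $B$ depends only on $z$. The neighborhood of every other node depends only on $y$.

The nodes of $B$ can send at most $2^{(k+1)|B|}$ tuples of messages. By (7), there are distinct $z,\tilde z\in\{1,2\}^{A^*}$ for which they send the same tuple. Consequently, every node sends the same message in $G(z,z)$ and in $G(z,\tilde z)$.

**Connectivity.** In $G(z,z)$, each good switch $v$ is attached only to the side of $h_{z_v}$, both through its handle and through its neighbors in $B$. The graph therefore has two components, one for each hub.

In $G(z,\tilde z)$, every node is still connected to a hub. Choose $v$ with $z_v\ne\tilde z_v$, and choose $u\in X_v^{\tilde z_v}$. The path
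$$h_{z_v},\ v',\ v,\ u,\ h_{\tilde z_v}$$
joins the two hubs, so this graph is connected. The protocol cannot decide connectivity.

**Bipartiteness.** Add the edge $h_1h_2$ to both graphs. Each hub still has the same neighborhood in the two graphs, so all messages still agree. Both graphs are now connected.

Each component of $G(z,z)$ is bipartite, with its hub and its good switches on one side and all other nodes on the other. Adding an edge between the two components preserves bipartiteness. In $G(z,\tilde z)$, the new edge closes the path above into a cycle of length five. Thus the protocol cannot decide bipartiteness, even on connected graphs. ∎
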